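# One island suffices: localization of Brownian motion in Poisson, Gaussian and inverse-square potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Brownian motion in a quenched random potential on $\mathbb R^d$, $d\ge2$, localizes with high probability in a single ball of polylogarithmic radius. The theorem covers Sznitman's soft Poisson obstacles and a general class of unbounded finite-range potentials, including Gaussian fields and attractive Poisson potentials with Coulomb singularities. It also covers the attenuated and renormalized inverse-square Poisson potentials. For the latter we prove both conjectures of Nelson and dos Santos, with explicit limits.

## 1. Introduction

Let $d\ge2$. Let $W$ be Brownian motion, with law $P_x$ when started at $x$, and let $V$ be a random potential with law $\mathbf P$. Put
$$A_t=\int_0^tV(W_s)\,ds,\qquad Z_t=E_0e^{A_t},\qquad dQ_t=Z_t^{-1}e^{A_t}\,dP_0 .$$
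The measure $Z_t\,Q_t(W_t\in dx)$ is the Feynman–Kac solution of the parabolic Anderson model $\partial_tu=\frac12\Delta u+Vu$, $u(0)=\delta_0$. The central prediction about this model is that its mass gathers on a few small, remote islands. In its strongest form, the prediction is that one island suffices.

### Previously known results

* **Soft Poisson obstacles.** Sznitman's pinning theorem [Sz, Ch. 6] localizes $W_t$ in a union of $t^{o(1)}$ islands of size $t^{o(1)}$.
* **Gaussian and attractive Poisson potentials.** Asymptotics of $\log Z_t$ were found by Carmona–Molchanov [CM], Gärtner–König–Molchanov [GKM] and Chen [Ch].
* **Inverse-square Poisson potentials.** Chen–Rosinski [CR] and Nelson–dos Santos [NS] found the order of $\log Z_t$. It is conjectured in [NS, §1.2] that the rescaled $\log Z_t$ has a nondegenerate limit law, and that its almost sure lower limit is deterministic.
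* **Lattice models.** One-island theorems are known for i.i.d. potentials with Pareto [KLMS], exponential [LM], Weibull [ST, FM] and double-exponential [BKS] tails. These proofs use precise extreme-value statistics. Ding and Xu [DX] treated hard Bernoulli obstacles (see also [DFSX]), and left soft obstacles and the continuum for future study.

To my knowledge, no one-island theorem was known for any of these continuum models in $d\ge2$.

### The potentials

Write $B(x,r)$ for open Euclidean balls and $B_r=B(0,r)$. For open $D$, let
$$\lambda(D)=\lambda(D;V)=\sup\Big\{\int Vf^2-\tfrac12\int|\nabla f|^2:\ f\in C_c^\infty(D),\ \|f\|_2=1\Big\}.$$
Let $\mathcal P$ be a homogeneous Poisson process. We consider three classes.

**(O) Soft obstacles.** $V(x)=-\sum_{y\in\mathcal P}w(x-y)$, where $w\ge0$ is bounded, measurable, compactly supported and not a.e. zero.

**(P) Potentials with high peaks.** $V$ is locally integrable and satisfies the following.

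* **(P1)** $V$ is $\mathbb Z^d$-stationary with a finite range of dependence, and $\sup_{[0,1]^d}V^-$ has a finite exponential moment.
* **(P2)** For some $\kappa\in(0,1]$, a.s. $\lambda(B_R)\le R^{2-\kappa}$ for large $R$. There is a deterministic $a(R)\to\infty$ such that for every $q>0$, in probability,
$$\lambda(B_{(\log R)^q})/a(R)\to0,\qquad \lambda(B_{R^{q}})/a(R)\to\infty .$$
* **(P3)** There is $b\ge2$ with the following property. Let $G_R$ be the closed set $\{x: V\le R^b\text{ on }B(x,R^{-b})\}$. Then a.s., for large $R$, we have $0\in G_R$, every component of $B_R\setminus G_R$ has diameter at most $1$, and $\lambda(B_R;2V)\le R^b$.

Condition (P2) concerns only the rough order of growth of $\lambda(B_R)$. Condition (P3) allows singularities, and is automatic if $\sup_{[0,1]^d}V^+$ has a moment of some positive order. Section 8 checks that class (P) contains:

1. every nonzero continuous centred stationary Gaussian field with compactly supported covariance;
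2. every $V=\sum_{y\in\mathcal P}\varphi(\cdot-y)$ where $\varphi$ is compactly supported, bounded below, positive on a set of positive measure, and $\varphi(x)\le C|x|^{-p}$ for some $p\in(0,2)$;
3. potentials with i.i.d. nonnegative values on unit cubes, whose tail is Pareto of index $p>d/2$, Weibull, or any iterated exponential.

**(H) Inverse-square potentials.** Here $d\ge3$, $\mathcal P$ has intensity one, and $0<\theta\le(d-2)^2/16$. The potential is $\theta$ times either an attenuated inverse-square potential [NS, Definition 1.1] or, for $d=3$, the renormalized potential $\int|x-y|^{-2}(\mathcal P(dy)-dy)$. All we use about these is [NS, Lemma 5.5]: a.s., for large $R$,
$$\sup_{B_R\setminus\mathcal P}|V-V_0|\le\log R,\qquad V_0(x):=\theta\sum_{y\in\mathcal P}|x-y|^{-2}\mathbf 1_{|x-y|\le1}.\tag{1.1}$$

### New results

**Theorem 1 (one island).** *Let $V$ belong to (O), (P) or (H). There are points $X_t$, depending only on $V$ and $t$, with the following property. Let $T_t$ be the hitting time of $\overline{B(X_t,(\log t)^5)}$. With $\mathbf P$-probability tending to one as $t\to\infty$,*
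$$Q_t\Big(T_t\le t,\ \ |W_s-X_t|\le(\log t)^{17}\text{ for all }s\in[T_t,t]\Big)\ \ge\ 1-e^{-(\log t)^2}.$$

The point $X_t$ maximizes an explicit score, defined in Section 5. The exponents $5$ and $17$ are not optimal. Hard obstacles and white noise are not treated.

For class (H), put
$$k=\Big\lfloor\frac{(d-2)^2}{8\theta}\Big\rfloor\ge2,\qquad\beta=\frac{k+1}{k-1},\qquad\chi=\frac{d(k-1)}2 .$$
For finite $Y\subset\mathbb R^d$ let $U_Y=\theta\sum_{y\in Y}|\cdot-y|^{-2}$ and $\lambda_Y=\lambda(\mathbb R^d;U_Y)$. Define
$$\mathfrak m=\frac{\operatorname{Leb}\{(y_1,\dots,y_k):\lambda_{\{0,y_1,\dots,y_k\}}>1\}}{(k+1)!},\qquad
\mathsf C=\mathfrak m\,|B_1|\,\frac{dk}{2^{d/2+1}}\,\frac{\Gamma(d+1)\Gamma(\chi)}{\Gamma(d+1+\chi)} .$$
Let $\Pi$ be a Poisson process on $\mathbb R^d\times(0,\infty)$ with intensity $\mu=dx\otimes\nu$, where $\nu(\lambda,\infty)=\mathfrak m\lambda^{-dk/2}$. Let
$$L_t=\max_{(x,\lambda)\in\Pi}\big(t\lambda-\sqrt{2\lambda}\,|x|\big),$$
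and let $(x_t,\lambda_t)$ be the maximizer.

**Theorem 2 (the conjectures of Nelson and dos Santos).** *In class (H) we have $0<\mathsf C<\infty$, and the following hold.*

*(a) As $T\to\infty$, $(T^{-\beta}\log Z_{Tt})_{t>0}$ converges in law to $(L_t)_{t>0}$, locally uniformly. Moreover,*
$$\big(t^{-k/(k-1)}X_t,\ t^{-\beta}\log Z_t\big)\Rightarrow(x_1,L_1),\qquad \mathbf P(L_1\le y)=\exp(-\mathsf Cy^{-\chi}).$$

*(b) Almost surely,*
$$\liminf_{t\to\infty}\ t^{-\beta}(\log\log t)^{1/\chi}\log Z_t=\mathsf C^{1/\chi}.$$

### Method

An island at $z$ with principal eigenvalue $\xi$ contributes about $\exp(t\xi-\text{travel cost})$. We determine the travel cost only up to a factor $1\pm\varepsilon$. This is enough because multiplying the cost by $1\pm\varepsilon$ amounts to dilating space. It therefore changes the expected number of islands above any given score by a factor $1+O(\varepsilon)$, whatever the law of $\xi$. Proposition 6.1 turns this observation into uniqueness of the best island.

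The idea that random positions separate the islands is due to Ding and Xu [DX], whose proof needs a rate of convergence for the travel cost. The dilation argument needs neither a rate nor eigenvalue statistics. Lemma 3.1 combines Agmon's weighted estimate with the averaging over spheres in [NS, §2.2]. The Poisson limit in Section 7 is in the spirit of [HMS].

## 2. Conventions

We use the IMS localization inequality
$$\lambda(D)\le\sup_x\lambda(D\cap B(x,r))+C r^{-2},\qquad r>0.\tag{2.1}$$
To prove it, multiply a test function by the translates of an $L^2$-normalized bump supported in $B_r$, and integrate over the translates.

For class (O) we use two theorems of Sznitman [Sz, §4.4 and §5.2]. Let $H_x$ be the hitting time of $\overline{B(x,1)}$, and let $e(x)=E_0[e^{A_{H_x}};H_x<\infty]$. There are a constant $c_*>0$ and a deterministic norm $\alpha_0$ such that a.s.
$$\lambda(B_r)\sim-c_*(\log r)^{-2/d}\quad(r\to\infty),\tag{2.2}$$
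$$-\log e(x)=\alpha_0(x)+o(|x|)\quad(|x|\to\infty).\tag{2.3}$$

We treat the three classes together, with the following notation.

* In (O): $\|x\|=\alpha_0(x)$, $c(\gamma)=1$, $a(R)=-(\log R)^{-1/d}$ and $\kappa=1$. Condition (P3) holds with $G_R=\mathbb R^d$.
* In (P) and (H): $\|x\|=|x|$ and $c(\gamma)=\sqrt{2\gamma}$.
* In (H): $a(R)=e^{\sqrt{\log R}}$ and $\kappa=1/2$. Lemma 7.1, whose proof is independent of Sections 3–6, gives (P3), and gives (P2) with almost sure convergence.

Fix a small $\varepsilon>0$. Constants $C$ are deterministic and do not depend on $\varepsilon$ or $R$. In Sections 3–6, $R$ is a power of $2$. The statements of Sections 3 and 4 hold almost surely for all large $R$, with a threshold depending only on $V$ and $\varepsilon$. Put
$$a=a(R),\qquad G=G_R,\qquad m=\lceil\log^2R\rceil,\qquad\ell=m^2.$$
For large $R$ we have $V\ge-m$ on $B_R$, by Borel–Cantelli or (1.1). Also $c(\gamma)\ge1$ for $\gamma\ge a$.

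*Blocks* are the closed cubes of side $m$ centred on $m\mathbb Z^d$. *Cells* are the closed cubes $C_z$ of side $\ell$ centred at $z\in\ell\mathbb Z^d$. Fix $K$ with $[-\frac12,\frac12]^d+\{\|x\|\le3\}\subset B_{K-1}$, and set
$$I_z=B(z,K\ell),\qquad\xi_z=\lambda(I_z).$$
Finally, let
$$\tau_r=\inf\{s:\|W_s-W_0\|\ge r,\ W_s\in G\}.$$
By (P3), a path inside $B_R$ satisfies $\|W_s-W_0\|\le r+1$ for $s\le\tau_r$.

## 3. The cost of travel

**Lemma 3.1.** *Let $D=B(z,\rho)\subset B_R$ with $\rho\ge2$. Let $v\ge0$ and $\lambda(D)+v^2/2+1/R\le\gamma\le R^2$. For $x\in G$ and every stopping time $\sigma$,*
$$E_x\big[e^{A_\sigma-\gamma\sigma+v|W_\sigma-x|};\ \sigma<\infty,\ W[0,\sigma]\subset B(z,\rho-1)\big]\le R^C.$$

*Proof.* We may assume $x\in B(z,\rho-1)$. Since $\lambda(D)\ge-m-C$, we have $|\gamma|\le R^2$ and $v\le2R$. By monotone convergence we may replace $V$ by $V\wedge n$, which is bounded on $D$. Put $\psi(y)=v|y-x|$ and
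$$g(y)=E_y\int_0^{\zeta}e^{A_s-\gamma s+\psi(W_s)}\,ds,$$
where $\zeta$ is the exit time from $D$. Then $g\in H^1_0(D)$ solves $(\gamma-\frac12\Delta-V)g=e^\psi$. Test this equation against $e^{-2\psi}g$ and write $f=e^{-\psi}g$:
$$\int f=\int\tfrac12|\nabla f|^2+\big(\gamma-V-\tfrac12v^2\big)f^2\ \ge\ R^{-1}\|f\|_2^2 .$$
Hence $\|f\|_2\le R|D|^{1/2}$.

Let $r\le R^{-b}$. On $B(x,r)$ we have $V-\gamma\le2R^b$ and $\psi\le2$. The exit time $T$ from this ball is independent of the exit point, which is uniform, and $E_xe^{2R^bT}\le2$. So $g(x)$ is at most $C$ plus twice the average of $g$ over $\partial B(x,r)$. Averaging over $r$ and using the $L^2$ bound gives $g(x)\le R^C$.

For $y\in B(z,\rho-1)$, restrict the integral defining $g(y)$ to $s\le R^{-2}$ and to paths that move by less than $1/R$ in that time. This gives $g(y)\ge R^{-2}e^{\psi(y)}/C$. The lemma follows from the strong Markov inequality $g(x)\ge E_x[e^{A_\sigma-\gamma\sigma}g(W_\sigma);\sigma<\zeta]$. ∎

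**Lemma 3.2.** *The blocks can be labelled good or bad so that the labels are stationary, have range of dependence $O(m)$, and $\mathbf P(\text{a given block is bad})\to0$ as $R\to\infty$. Moreover, if $x\in G\cap B_{3R/4}$ lies in a good block and $a\le\gamma\le R^2$, then*
$$E_x\big[e^{A_{\tau_m}-\gamma\tau_m}\big]\le R^Ce^{-(1-2\varepsilon)c(\gamma)m}.\tag{3.1}$$

*Proof.* **Classes (P) and (H).** Call the block centred at $y$ good if $\lambda(B(y,Km))\le\varepsilon a/2$. In (H), use $V_0$ in this definition. A block is good with probability tending to one, by (P2). For the good blocks in question, $\lambda(B(y,Km);V)+1/R\le\varepsilon\gamma$, where in (H) we use (1.1). Lemma 3.1 with $v=\sqrt{2(1-\varepsilon)\gamma}$ gives (3.1).

**Class (O).** Call the block good if
$$\lambda(B(y,Km))\le2a/\varepsilon\qquad\text{and}\qquad\sup_{x\in\text{block}}E_xe^{A_{\tau_m}}\le e^{-(1-\varepsilon)m}.$$
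By Hölder's inequality and Lemma 3.1 with $v=0$,
$$E_xe^{A_{\tau_m}-a\tau_m}\le\big(E_xe^{A_{\tau_m}}\big)^{1-\varepsilon}\big(E_xe^{A_{\tau_m}-a\tau_m/\varepsilon}\big)^{\varepsilon}\le R^Ce^{-(1-\varepsilon)^2m}.$$
This gives (3.1). The first condition holds with probability tending to one by (2.2).

For the second condition, put $\delta=\varepsilon/6$. Cover the block by a bounded number of $\|\cdot\|$-balls of radius $\delta m$. By stationarity it suffices to treat $\|x\|\le\delta m$. Let $T$ be the exit time from $\{\|y\|<(1-\delta)m\}$, and let $F(y)=E_ye^{A_T}$. Since $V\le0$, we have $E_xe^{A_{\tau_m}}\le F(x)$.

Cover the boundary of this set by $O(m^d)$ unit balls. Then (2.3) gives, a.s. for large $m$,
$$F(0)\le e^{-(1-2\delta)m},\qquad \inf_{\|x\|\le\delta m}e(x)\ge e^{-2\delta m}.$$
By the strong Markov property,
$$F(0)\ge E_0[e^{A_{H_x}};H_x<T]\inf_{\overline{B(x,1)}}F\ \ge\ (e(x)-F(0))\inf_{\overline{B(x,1)}}F .$$
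The function $F$ solves $\frac12\Delta F+VF=0$ in a region where $|V|=O(\log m)$. Harnack's inequality [GT, Theorem 8.20] holds on unit balls with constant $\exp(C(1+\sup|V|^{1/2}))$. So the last infimum is at least $e^{-\delta m}F(x)$. Therefore $F(x)\le2e^{-(1-5\delta)m}\le e^{-(1-\varepsilon)m}$. ∎

For $a\le\gamma\le R^2$, let $D_\gamma$ be the union of the cells $C_z$ with $|z|\le R/2$ and $\xi_z\le\gamma-1/R$.

**Proposition 3.3.** *For $a\le\gamma\le R^2$, $x\in G$ and $s,r\ge0$,*
$$E_x\Big[e^{A_s};\ W[0,s]\subset D_\gamma,\ \max_{u\le s}\|W_u-x\|\ge r\Big]\le\exp\big\{\gamma s-(1-\varepsilon)c(\gamma)r+2c(\gamma)\ell\big\}.$$

*Proof.* It suffices to prove this with $C\varepsilon$ in place of $\varepsilon$. Write $c=c(\gamma)$.

**Step 1: bad blocks are sparse.** Call a block *spoiled* if it is bad or touches a bad block. This has probability $p_R\to0$. At most $C^N$ connected families of $N$ blocks contain a given block. Among any $\varepsilon N$ blocks there are $\varepsilon N/C$ that are spoiled independently.

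Fix a constant $C_1$. The probability that some connected family of $N\ge m/C_1$ blocks meets $B_R$ and contains more than $\varepsilon N$ spoiled blocks is therefore at most
$$CR^d\sum_{N\ge m/C_1}\big(2Cp_R^{\varepsilon/C}\big)^N\le1/R$$
for large $R$. By Borel–Cantelli we may assume there is no such family.

**Step 2: travelling distance $\ell$.** Let $x\in G\cap C_z$, where $C_z$ is one of the cells forming $D_\gamma$. We claim that
$$E_x\big[e^{A_{\tau_\ell}-\gamma\tau_\ell}\big]\le\vartheta:=e^{-(1-C\varepsilon)c\ell}.\tag{3.2}$$
Put $T_0=0$. Let $S_i$ be the first time $\ge T_{i-1}$ at which $W$ lies both in $G$ and in a good block. Let $T_i-S_i$ be the time $\tau_m$ for the path restarted at $S_i$. Call $[S_i,T_i]$ a *step*, and let $n$ be the number of steps completed by time $\tau_\ell$.

The path $W[0,\tau_\ell]$ meets a connected family of $N\ge m/C_1$ blocks, for a suitable $C_1$. Between steps, every point of the path that lies in $G$ lies in a bad block. By (P3), every other point between steps is within distance $1$ of such a point. So between steps the path meets only spoiled blocks. Each step meets at most $C$ blocks. Hence $N\le C(n+1)+\varepsilon N$, and so $N\le2C(n+1)$.

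Replace each step, including a possible unfinished one, by its chord. These chords and the visited spoiled blocks form a connected set containing $x$ and $W_{\tau_\ell}$. Adding their diameters gives
$$\ell\le(n+1)(m+1)+Cm\,\varepsilon N\le(1+C\varepsilon)(n+1)m .$$
Thus every path completes at least $n_0=\lfloor(1-C\varepsilon)m\rfloor$ steps.

Apply the strong Markov property at $S_1,T_1,\dots,S_{n_0},T_{n_0}$. Bound each of these steps by (3.1). Bound each of the other $n_0+1$ pieces by Lemma 3.1 with $D=I_z$ and $v=0$. The result is
$$R^{C(2n_0+1)}e^{-(1-2\varepsilon)cmn_0}.$$
Since $m\log R=o(\ell)$ and $c\ge1$, this proves (3.2).

**Step 3: iteration.** Let $0=\sigma_0<\sigma_1<\cdots$ be the iterates of $\tau_\ell$. On the event in the proposition, $\sigma_j\le s<\sigma_{j+1}$ for some $j\ge r/(\ell+1)-1$. Use (3.2) for the first $j$ pieces and Lemma 3.1 for the last piece. Summing over $j$ bounds the expectation by $2e^{\gamma s}R^C\vartheta^{\,r/(\ell+1)-1}$, which is enough. ∎

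## 4. Matching lower bounds

**Proposition 4.1.** *Let $|z|\le R/2$ and $\xi_z\ge a$, and put $c=c(\xi_z)$.*

*(a) If $|w-z|\le\ell^{4/3}$ and $s\ge0$, then $E_we^{A_s}\ge\exp(s\xi_z-c\ell^3)$.*

*(b) Suppose $\|z\|\ge\ell^4$. In classes (P) and (H), suppose also that $t\xi_z\ge c|z|$. Then*
$$\log Z_t\ge t\xi_z-(1+\varepsilon)c\|z\|.$$

*Proof.* (a) Let $\phi\ge0$ be the $L^2$-normalized principal Dirichlet eigenfunction in $I_z$ for the potential $V\wedge n$. Its eigenvalue $\xi^{(n)}$ increases to $\xi_z$. By (P3),
$$\tfrac12\|\nabla\phi\|_2^2\le\lambda(B_R;2V)-2\xi^{(n)}\le2R^b .$$
Nash's inequality $\|\phi\|_2^{1+2/d}\le C\|\nabla\phi\|_2\|\phi\|_1^{2/d}$ gives $\|\phi\|_1\ge R^{-C}$. The eigenfunction expansion, followed by $n\to\infty$, now yields
$$\int_{I_z}E_ye^{A_s}\,dy\ge R^{-C}e^{s\xi_z},\qquad s\ge0.\tag{4.1}$$

Put $u=1/c\le1$, so that $u\xi_z\le c$. If $s\le u$, the claim follows from $E_we^{A_s}\ge\frac12e^{-m}$. Suppose $s>u$. The time-$u$ transition density from $w$ to any point of $I_z$, killed outside $B_R$, is at least $e^{-Cc\ell^{8/3}}$. On the surviving paths $A_u\ge-m$. The Markov property at time $u$ and (4.1) give (a).

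(b) In class (O) we have $V\le0$, so by (a)
$$Z_t\ge E_0[e^{A_{H_z+t}};H_z<\infty]\ge e(z)\,e^{t\xi_z-\ell^3}.$$
Now apply (2.3).

In classes (P) and (H), put $u=|z|/c$. The hypothesis gives $u\le t/2$. By the Cameron–Martin formula and symmetry,
$$P_0\big(|W_s-sz/u|<1\text{ for all }s\le u\big)\ge e^{-|z|^2/(2u)-Cu}.$$
We claim that $A_u\ge-o(a)\,u$ on this event. In (H) this follows from $V\ge-\log R$.

In (P), sum $\sup V^-$ over the unit lattice cubes within distance $1$ of the segment $[0,z]$. By (P1), Chernoff's bound and Borel–Cantelli, the sum is at most $C|z|$ for all but finitely many $z\in\mathbb Z^d$. On our event the path spends time at most $C/c$ in each cube. Hence $A_u\ge-Cu$, which proves the claim.

Applying (a) at time $u$ gives
$$\log Z_t\ge-\frac{|z|^2}{2u}-o(a)\,u+(t-u)\xi_z-c\ell^3 .$$
Since $|z|^2/(2u)=u\xi_z=c|z|/2$, $a\le\xi_z$ and $|z|\ge\ell^4$, this proves (b). ∎

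## 5. Reduction to a competition between cells

Let $R=R(t)$ be the least power of $2$ with $R\ge t^{4/\kappa}$. Then $\ell\asymp(\log t)^4$. For $z\in\ell\mathbb Z^d$ with $a\le\xi_z\le R^{2-\kappa}$, define
$$\Psi_z=t\xi_z-c(\xi_z)\|z\|,\qquad\Psi_z^\pm=t\xi_z-(1\mp\varepsilon)c(\xi_z)\|z\| .$$
For all other $z$, set these scores equal to $-\infty$. **Let $X_t$ be a maximizer of $\Psi_z$**, with ties broken by a fixed rule. It does not depend on $\varepsilon$. Put
$$M^\pm=\max_z\Psi_z^\pm,\qquad \mathcal S=\{z:\Psi_z^+\ge M^-\}.$$
Note that $X_t\in\mathcal S$. Let $\mathcal E_z$ be the event that $W[0,t]$ stays in $B_{R/8}$, meets $C_z$, and meets no cell with a larger value of $\xi$.

**Proposition 5.1.** *With probability tending to one, and in class (H) almost surely for all large $t$, we have $M^-\ge t(a+|a|/2)$, every $z\in\mathcal S$ has $|z|\le R/2$, and*
$$M^-\le\log Z_t\le M^+,\qquad Q_t\Big(\bigcup_{z\in\mathcal S}\mathcal E_z\Big)\ge1-e^{-\ell^2}.$$

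*Proof.* By (P2) or (2.2), together with (2.1), the following two facts hold in the stated sense.

* We have $\xi_z<a$ whenever $\|z\|\le\ell^4$.
* Some $z$ with $|z|\le2\sqrt t$ has $\xi_z\ge2a$ in (P) and (H), or $\xi_z\ge a/4$ in (O).

The second fact gives $M^-\ge t(a+|a|/2)\ge-t$. If $|z|>R/2$, then $\Psi^+_z\le-R/C$ by the choice of $R$, so $z\notin\mathcal S$. The maximizer of $\Psi^-$ therefore satisfies the hypotheses of Proposition 4.1(b). Hence $\log Z_t\ge M^-$.

For the upper bounds we split the paths into three types.

**Paths leaving $B_{R/8}$.** Let $R'\ge R$ be a power of $2$, and consider the paths with $R'/8\le\max_{s\le t}|W_s|<R'/4$. Apply Proposition 3.3 at scale $R'$, with $\gamma=1$ in (O) and $\gamma=2R'^{\,2-\kappa}$ otherwise. Since $t\gamma=o(c(\gamma)R')$, these paths contribute at most $e^{-R'/C}$ to $Z_t$. The sum over $R'$ is at most $e^{M^--\ell^3}$.

**Paths in $B_{R/8}$ that meet only cells with $\xi<a$.** Apply Proposition 3.3 with $\gamma=a+1/R$ and $r=0$. These paths contribute at most $\exp(ta+1+2c(\gamma)\ell)\le e^{M^--\ell^3}$.

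**Paths in $\mathcal E_z$ with $\xi_z\ge a$.** Apply Proposition 3.3 with $\varepsilon/2$ in place of $\varepsilon$, with $\gamma=\xi_z+1/R$ and with $r=\|z\|-C\ell$. Since $\|z\|\ge\ell^4$,
$$E_0[e^{A_t};\mathcal E_z]\le e^{\Psi_z^+-\ell^3}.$$

There are at most $R^d$ relevant cells, and $\Psi_z^+<M^-\le\log Z_t$ for $z\notin\mathcal S$. Summing proves the remaining claims. ∎

## 6. There is only one winner

**Proposition 6.1.** *Let $\varepsilon=n^{-5}$, with $n$ an integer. Then*
$$\lim_{n\to\infty}\limsup_{t\to\infty}\mathbf P(\operatorname{diam}\mathcal S>4K\ell)=0 .$$

We prove this here for (O) and (P). Class (H) is treated in Section 7.

*Proof.* The variables $\xi_z$ are identically distributed. Any family of them whose indices are pairwise more than $4K\ell$ apart is independent. Let $p=\mathbf P(a\le\xi_0\le R^{2-\kappa})$. By (P2) or (2.2), $p\to0$. By Proposition 5.1, $p>0$ for large $t$. Define
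$$N^-(y)=\mathbf E\,\#\{z:\Psi_z^->y\},\qquad N^+(y)=\mathbf E\,\#\{z:\Psi_z^+\ge y\}.$$

**Dilation.** The number of lattice points in a $\|\cdot\|$-ball is asymptotic to a constant times the $d$-th power of its radius. So there is $C_\varepsilon$, independent of $\ell$, such that for every real $\varrho$,
$$\#\{z\in\ell\mathbb Z^d:(1-\varepsilon)\|z\|\le\varrho\}\le(1+C\varepsilon)\,\#\{z\in\ell\mathbb Z^d:(1+\varepsilon)\|z\|<\varrho\}+C_\varepsilon .$$
Put $\varrho=(t\xi_0-y)/c(\xi_0)$ and integrate over the event $\{a\le\xi_0\le R^{2-\kappa}\}$. Since each $\xi_z$ has the law of $\xi_0$, we obtain
$$N^+(y)\le(1+C\varepsilon)N^-(y)+C_\varepsilon p\qquad\text{for all }y.\tag{6.1}$$

**Levels.** The function $N^-$ is finite, nonincreasing and right-continuous. It vanishes for large $y$ and tends to infinity as $y\to-\infty$. For $1\le j\le n^3$ put
$$y_j=\min\{y:N^-(y)\le j/n^2\},\qquad \mathcal S_j^-=\{z:\Psi_z^->y_j\},\qquad \mathcal S_j^+=\{z:\Psi_z^+\ge y_j\},$$
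and let $\mathcal S_0^-=\emptyset$. The sets $\mathcal S_j^-$ increase with $j$, and $\mathcal S_j^-\subset\mathcal S_j^+$. Also
$$N^-(y_j)\le j/n^2\le N^-(y_j-)\le N^+(y_j).$$
Together with (6.1), this gives for large $t$
$$\mathbf E\,\#(\mathcal S_j^+\setminus\mathcal S_j^-)\le Cn^{-4},\qquad\mathbf E\,\#(\mathcal S_j^-\setminus\mathcal S_{j-1}^-)\le Cn^{-2}.$$
We deduce that each of the following fails with probability at most $C/n$.

1. *For every $j$, $\mathcal S_j^+=\mathcal S_j^-$.* This is a union bound over the $n^3$ levels.
2. *No set $\mathcal S_j^-\setminus\mathcal S_{j-1}^-$ contains two points more than $4K\ell$ apart.* By independence, the expected number of such pairs is at most $n^3(Cn^{-2})^2$.
3. *The set $\mathcal S_{n^3}^+$ is nonempty.* Its expected size is at least $n$. Split $\ell\mathbb Z^d$ into $C$ classes, each indexing independent variables. One class carries expectation at least $n/C$, so the failure probability is at most $e^{-n/C}$.

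Suppose all three hold, and let $j$ be the first index with $\mathcal S_j^-\ne\emptyset$. Then $M^->y_j$, and so
$$\mathcal S\subset\mathcal S_j^+=\mathcal S_j^-=\mathcal S_j^-\setminus\mathcal S_{j-1}^- .$$
The last set has diameter at most $4K\ell$. ∎

**Proof of Theorem 1.** Work on the event that the conclusions of Sections 3–5 hold and $\operatorname{diam}\mathcal S\le4K\ell$. Since $X_t\in\mathcal S$, all cells indexed by $\mathcal S$ lie in $B(X_t,(\log t)^5)$. Thus $T_t\le t$ on $\mathcal E_z$ for each $z\in\mathcal S$.

Let $\sigma$ be the first time $\ge T_t$ at which $W\in G$. By (P3), the path moves by at most $1$ between $T_t$ and $\sigma$. In particular $|W_\sigma-z|\le\ell^{4/3}$ for $z\in\mathcal S$.

Fix $z\in\mathcal S$ and put $\gamma=\xi_z+1/R$. For $w\in G$ with $|w-z|\le\ell^{4/3}$ and for $s\le t$, Propositions 3.3 and 4.1(a) give
$$E_w\Big[e^{A_s};\,W[0,s]\subset D_\gamma,\ \max_{u\le s}\|W_u-w\|\ge\ell^4\Big]\le e^{-\ell^3}E_we^{A_s}.$$
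By the strong Markov property at $\sigma$,
$$Q_t\Big(\mathcal E_z,\ \sigma\le t,\ \max_{\sigma\le u\le t}\|W_u-W_\sigma\|\ge\ell^4\Big)\le e^{-\ell^3}.$$
Sum over the boundedly many $z\in\mathcal S$ and use Proposition 5.1. Since $\ell^4\asymp(\log t)^{16}$, the inequality in Theorem 1 holds on our event. That inequality does not involve $\varepsilon$, so Proposition 6.1 shows that its probability tends to one. ∎

## 7. The inverse-square model

### Clusters

A *cluster* is a subset $Y\subset\mathcal P$ with $k+1$ points. Let $x_Y$ be its barycentre. Recall Hardy's inequality, whose constant is sharp:
$$\frac{(d-2)^2}8\int\frac{f^2}{|x|^2}\le\frac12\int|\nabla f|^2 .$$
It shows that $\lambda_Y=0$ if $\#Y\le k$. If $\#Y=k+1$, apply (2.1) with $r=\operatorname{diam}(Y)/5$. Every ball of radius $2r$ contains at most $k$ points of $Y$, so
$$\lambda_Y\le C\operatorname{diam}(Y)^{-2}.\tag{7.1}$$

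By Fatou's lemma, $\lambda_Y$ is lower semicontinuous in the positions of the points. It is positive when all $k+1$ points coincide, because $(k+1)\theta$ exceeds Hardy's constant. Also $\lambda_{sY}=s^{-2}\lambda_Y$. Hence the set defining $\mathfrak m$ is bounded and has nonempty interior, so $0<\mathfrak m<\infty$. By Mecke's formula and scaling, the marks $(x_Y,\lambda_Y)$ of the clusters with $\lambda_Y>0$ have intensity exactly $\mu$.

Fix $q$ with $d/(dk+1)<q<1/k$. In particular $q>1/(k+1)$.

**Lemma 7.1.** *Condition (P3) holds. Almost surely, for large $r$ and every ball $B(x,\rho)\subset B_r$ with $\rho>4$,*
$$\max_{x_Y\in B(x,\rho-4)}\lambda_Y-\log^2r\ \le\ \lambda(B(x,\rho))\ \le\max_{x_Y\in B(x,\rho+1)}\lambda_Y+r^{2q}\log^2r,\tag{7.2}$$
*where the maxima are over clusters and an empty maximum is $0$. Moreover, almost surely for large $r$,*
$$r^{1/k}\le\lambda(B_r)\le r^{2/k+o(1)},\qquad\max_{|x_Y|\le r}\lambda_Y\le r^{2/k+o(1)}.\tag{7.3}$$

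*Proof.* First-moment bounds and Borel–Cantelli along powers of $2$ give the following, a.s. for large $r$. Within $B_{2r}$:

* each unit ball contains at most $\log r$ points of $\mathcal P$;
* each ball of radius $2r^{-q}$ contains at most $k+1$ points;
* distinct points are at distance at least $r^{-2}$.

By (1.1), for $\varrho<1/2$ we then have
$$V\le U_{\mathcal P\cap B(y,2\varrho)}+C\varrho^{-2}\log r\quad\text{on }B(y,\varrho)\cap B_r .\tag{7.4}$$
Taking $\varrho=r^{-q}$ and using (2.1) gives the upper bound in (7.2).

Taking $\varrho=r^{-2}/5$ gives $\lambda(B_r;2V)\le r^5$, since $2\theta$ does not exceed Hardy's constant. With $b=7$, the set $B_r\setminus G_r$ lies in the disjoint balls of radius $r^{-3}$ around the points of $\mathcal P$. Since $0\notin\mathcal P$, this proves (P3).

For the lower bound in (7.2), note that $V\ge U_Y-C\log r$ on $B_r$. The bound is trivial unless $\lambda_Y$ exceeds a large constant. In that case $\operatorname{diam}Y\le1$ by (7.1). By (2.1), some unit ball $B$ has $\lambda(B;U_Y)\ge\lambda_Y-C>\theta(k+1)$. This ball must come within distance $1$ of $Y$, so it lies in $B(x_Y,4)$. This proves the lower bound.

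The upper bounds in (7.3) follow from the formula for $\mu$, Borel–Cantelli and (7.2). Finally, each unit cube independently contains a cluster with $\lambda_Y>2r^{1/k}$ with probability at least $r^{-d/2}/C$. Borel–Cantelli and (7.2) give the lower bound in (7.3). ∎

### Coupling with the Poisson limit

**Lemma 7.2.** *One can couple $\mathcal P$ and $\Pi$ so that, on $\mathcal U=\{(x,\lambda):\lambda>(1+|x|)^{2q}\}$, the cluster marks and $\Pi$ a.s. differ in only finitely many points.*

*Proof.* For $j\in\mathbb Z^d$ let $J_j=j+[0,1)^d$. Let $\zeta_j$ consist of the marks in $\mathcal U$ of the clusters contained in $J_j$. These point processes are independent. By (7.1), a cluster with mark in $\mathcal U$ and barycentre in $J_j$ has diameter $O(|j|^{-q})$. This has two consequences.

* The expected number of such clusters not contained in $J_j$ is $O(|j|^{-q(dk+1)})$, because their barycentres lie within $O(|j|^{-q})$ of $\partial J_j$.
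* The expected number of pairs of distinct points of $\zeta_j$ is $O(|j|^{-qd(k+1)})$. Indeed, two overlapping clusters place at least $k+2$ points in a set of diameter $O(|j|^{-q})$, and disjoint pairs contribute $O(|j|^{-2qdk})$.

Both bounds are summable in $j$, by the choice of $q$.

Consider any point process with $N$ points. The measure $\mathbf P(N=1,\text{ the point lies in }\cdot\,)$ differs from its intensity by total mass at most $\mathbf EN(N-1)$, and $\mathbf P(N\ge2)\le\mathbf EN(N-1)$. So the total variation distances between $\zeta_j$ and the restriction of $\Pi$ to $\mathcal U\cap(J_j\times(0,\infty))$ are summable. Couple these pairs optimally and independently, and sample $\Pi$ independently outside $\mathcal U$. By Borel–Cantelli, only finitely many pairs disagree, and only finitely many clusters with mark in $\mathcal U$ are not contained in a cube. ∎

For $s\in[\frac12,2]$ put $\psi_t^s(x,\lambda)=(t\lambda-s\sqrt{2\lambda}|x|)^+$. This function is nondecreasing and $t$-Lipschitz in $\lambda\ge0$. Also $\max_\Pi\psi_t^s=sL_{t/s}$.

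**Lemma 7.3.** *There is $\delta>0$ such that, with $e_t=t^{\beta-\delta}$, the following hold a.s. for large $t$.*

*(i) If $\Psi_z^+>e_t$, then some $(x,\lambda)\in\Pi$ satisfies $|x-z|\le2K\ell$ and $\psi_t^{1-\varepsilon}(x,\lambda)\ge\Psi_z^+-e_t$.*

*(ii) $M^-\ge\max_\Pi\psi_t^{1+\varepsilon}-e_t$.*

*Proof.* Put $r=t^{k/(k-1)+\eta}$ with $\eta>0$ small. A positive score requires $|x|\le Ct\sqrt\lambda$. So by (7.3), all cells and clusters with positive score lie in $B_{r/2}$.

For (i), apply the upper bound in (7.2) to $I_z$. For (ii), apply the lower bound in (7.2) to $I_z$, where $C_z$ contains $x_Y$. Cells with $\xi_z<a$ cause no difficulty here, because $M^-\ge ta$. By the monotonicity and Lipschitz property of $\psi_t^s$, both statements hold for the cluster marks in place of $\Pi$, with error at most
$$t\,r^{2q}\log^2r+C\ell\,r^{1/k+o(1)} .$$
Since $q<1/k$, this is less than $e_t/2$ when $\eta$ and $\delta$ are small.

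It remains to pass to $\Pi$. A point outside $\mathcal U$ with positive score satisfies $\sqrt\lambda\le(1+Ct\sqrt\lambda)^q$. Its score is therefore $O(t^{(1+q)/(1-q)})$, and $(1+q)/(1-q)<\beta$. The finitely many exceptional points in Lemma 7.2 have scores $O(t)$. For small $\delta$, the two processes thus have the same points with score above $e_t/2$. ∎

Proposition 5.1 and Lemma 7.3 give, almost surely for large $t$,
$$(1+\varepsilon)L_{t/(1+\varepsilon)}-e_t\ \le\ \log Z_t\ \le\ (1-\varepsilon)L_{t/(1-\varepsilon)}+e_t .\tag{7.5}$$

For $y>0$, the substitution $\lambda=yu/t$ gives a beta integral:
$$\mu\{\psi_t^1>y\}=|B_1|\int_{y/t}^\infty\Big(\frac{t\lambda-y}{\sqrt{2\lambda}}\Big)^d\nu(d\lambda)=\mathsf C\,(y/t^\beta)^{-\chi}.\tag{7.6}$$
Hence $\mathbf P(L_t\le y)=\exp(-\mathsf C(y/t^\beta)^{-\chi})$, and for each fixed $t$ the maximizer is a.s. unique. The process $L$ is finite, nondecreasing and convex, hence continuous. The map
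$$(x,\lambda)\mapsto(T^{k/(k-1)}x,\ T^{2/(k-1)}\lambda)\tag{7.7}$$
preserves $\mu$. It multiplies all scores by $T^\beta$ when $t$ is replaced by $Tt$.

**Proof of Proposition 6.1 in class (H).** With probability tending to one, $M^->e_t$. By Lemma 7.3, every $z\in\mathcal S$ is then within $2K\ell$ of the position of a point $(x,\lambda)\in\Pi$ with
$$\psi_t^{1-\varepsilon}(x,\lambda)\ge\psi_t^{1+\varepsilon}(x_t,\lambda_t)-2e_t .$$
Consider the probability that a point other than $(x_t,\lambda_t)$ satisfies this inequality. By (7.7), it equals the same probability at time $1$ with $e_t$ replaced by $t^{-\delta}$. At time $1$ the maximizer is unique and has positive score, and only finitely many points have $\psi_1^{1/2}$ above any positive level. So the probability tends to zero as $t\to\infty$ and then $\varepsilon\to0$. Outside these exceptional events, $\mathcal S\subset\overline{B(x_t,2K\ell)}$. ∎

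This completes the proof of Theorem 1. It also shows that $|X_t-x_t|\le2K\ell$ with probability tending to one.

**Proof of Theorem 2.** Part (a) follows from this last fact, (7.5)–(7.7) and the continuity of $L$, on letting $\varepsilon\to0$.

By (7.5), it suffices to prove (b) with $L_t$ in place of $\log Z_t$. Fix $y>0$, and put $h(t)=yt^\beta(\log\log t)^{-1/\chi}$ and $p=\mathsf Cy^{-\chi}$. Then
$$\mathbf P(L_t\le h(t))=(\log t)^{-p}.$$

Suppose $p>1$. These probabilities are summable along $t=\rho^n$ for every $\rho>1$. Borel–Cantelli, monotonicity of $L$ and $\rho\downarrow1$ show that the lower limit is at least $y$.

Suppose $p<1$. Put $t_n=\exp(n^{1/p})$, $l_n=h(t_n)/t_n$ and $F_n=\{\psi_{t_n}^1>h(t_n)\}$. Then $\mu(F_n)=\log n$ and $F_n\subset\{\lambda>l_n\}$. For large $n$ the sets $F_n\cap\{\lambda\le l_{n+1}\}$ are disjoint, and each contains no point of $\Pi$ with probability at least $1/n$. By independence, infinitely many of them contain no point. On the other hand,
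$$\mu\big(F_n\cap\{\lambda>l_{n+1}\}\big)\le Ct_n^d\,l_{n+1}^{-\chi}=O\big((t_n/t_{n+1})^d\log n\big),$$
which is summable because $1/p>1$. So $L_{t_n}\le h(t_n)$ infinitely often, and the lower limit is at most $y$.

The lower limit is therefore the value of $y$ at which $p=1$, namely $\mathsf C^{1/\chi}$. ∎

## 8. The examples belong to class (P)

**Gaussian fields.** By Fernique's theorem, $\sup_{[0,1]^d}|V|$ has Gaussian tails. This gives (P1), (P3) and $\lambda(B_R)\le C\sqrt{\log R}$ a.s. for large $R$. Choose a normalized test function $f$ such that $\int Vf^2$ has positive variance. Well-separated translates of $f$ give order $R^d$ independent copies of this variable. Hence $\lambda(B_R)\ge\sqrt{\log R}/C$ with probability tending to one. So (P2) holds with $a(R)=(\log R)^{1/4}$.

**Poisson potentials.** Condition (P1) is clear. Almost surely for large $R$, at most $n\le\log R$ points influence any unit ball meeting $B_R$. By (2.1), convexity of $\lambda$ in the potential, and scaling,
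$$\lambda(B_R;2V^+)\le\lambda\big(\mathbb R^d;C(\log R)|x|^{-p}\big)+C\le C(\log R)^{2/(2-p)}.$$
Condition (P3) now follows from the separation of the points, as in Lemma 7.1.

By the Lebesgue differentiation theorem, there are a normalized test function $f$, a ball $B$ and $c_0>0$ with $\int\varphi(x-y)f(x)^2dx\ge c_0$ for $y\in B$. With probability $R^{-o(1)}$, the ball $B$ contains $\lceil\sqrt{\log R}\rceil$ points and no other point influences the support of $f$. Using independent translates, $\lambda(B_R)\ge\sqrt{\log R}/C$ with probability tending to one. Again $a(R)=(\log R)^{1/4}$ works.

**Independent values on unit cubes.** Conditions (P1) and (P3) are clear, and
$$\sup_{B_{R-d}}V-d\pi^2/2\le\lambda(B_R)\le\sup_{B_R}V .$$
For the Pareto tail $u^{-p}$, the maximum is $R^{d/p+o(1)}$ with $d/p<2$, and we take $a(R)=e^{\sqrt{\log R}}$. For the Weibull tail $e^{-u^p}$, it is of order $(\log R)^{1/p}$, and we take $a(R)=(\log R)^{1/(2p)}$. For an $n$-fold exponential tail, it is of the order of the $n$-fold logarithm $\log_nR$, and we take $a(R)=(\log_nR)^{1/2}$.
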